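\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\lines}{\mathrm{lines}}
\newcommand{\hyps}{\mathrm{hyperplanes}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{mainPrime}{Theorem \ref{main}$'$}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{Sticky Furstenberg sets in dimensions up to six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An $s$-Furstenberg set in $\RR^d$ contains an $s$-dimensional subset of a line in each direction. It is sticky if these lines can be chosen to form a set of packing dimension $d-1$. For $d\leq 6$ and every $0<s\leq1$, we prove that the least Hausdorff dimension of a sticky $s$-Furstenberg set is $\frac{d-1}{2}+\frac{d+1}{2}s$. The case $d=3$, $s=1$ contains the sticky Kakeya theorem of Wang and Zahl.
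\end{abstract}

\section{Introduction}

Let $0<s\leq 1$. A set $E\subset\RR^d$ is an \emph{$s$-Furstenberg set} if each direction is represented by a line $\ell$ with $\dim_H(E\cap\ell)\geq s$. The Furstenberg set conjecture predicts that
\begin{equation}\label{bound}
\dim_H E\geq \frac{d-1}{2}+\frac{d+1}{2}\,s.
\end{equation}
It was recorded by Wolff \cite{Wo} for $d=2$ and formulated by Zhang \cite{Zh} for larger $d$. In the plane, Orponen and Shmerkin \cite{OS1} proved it for almost Ahlfors regular families of lines, and Ren and Wang \cite{RW} proved it in general.

The case $s=1$ contains the Kakeya set conjecture. Building on ideas of Katz, \L{}aba and Tao \cite{KLT}, Wang and Zahl proved that conjecture in $\RR^3$, first for sticky sets \cite{WZ1} and then for all sets \cite{WZ2}. Sticky Kakeya sets in higher dimensions were studied by Rai Choudhuri \cite{RC} and Kulkarni \cite{Ku}. Recent preprints of OpenAI prove the Kakeya maximal conjecture in $\RR^3$ \cite{OA1} and the set conjecture in $\RR^4$ \cite{OA2}, and a further manuscript, described in \cite{Ku}, is reported to settle all dimensions.

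For $s<1$, however, even the Kakeya maximal conjecture gives only $\dim_HE\geq ds$, which is smaller than \eqref{bound}. Other recent Furstenberg estimates in higher dimensions \cite{OS2,CSWZ} require a local non-concentration condition that does not follow from a bound on Hausdorff dimension. We assume nothing about the sets $E\cap\ell$ beyond their dimension, and we impose on the lines the hypothesis of \cite{WZ1}.

\begin{defn}\label{sticky}
A set $E\subset\RR^d$ is a \emph{sticky $s$-Furstenberg set} if there is a set $L$ of lines, of packing dimension $d-1$ and containing a line in every direction, such that $\dim_H(E\cap\ell)\geq s$ for all $\ell\in L$.
\end{defn}

\begin{conj}\label{conj}
Every sticky $s$-Furstenberg set in $\RR^d$ satisfies \eqref{bound}.
\end{conj}

\begin{thm}\label{main}
Let $2\leq d\leq 6$ and $0<s\leq 1$. Every sticky $s$-Furstenberg set in $\RR^d$ satisfies \eqref{bound}, and equality is attained.
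\end{thm}

Thus the sharp bounds in $\RR^3,\ldots,\RR^6$ are $1+2s$, $\frac{3+5s}{2}$, $2+3s$ and $\frac{5+7s}{2}$. The main difficulty lies in dimensions five and six. Like the theorem of \cite{WZ1}, the lower bound is stable.

\begin{mainPrime}
Let $2\leq d\leq6$, $0<s\leq1$ and $\kappa>0$. There is $\eta>0$ such that \eqref{bound} holds up to an error $\kappa$ whenever $E$ satisfies Definition \ref{sticky} with the weaker condition $\dim_PL\leq d-1+\eta$.
\end{mainPrime}

The proof uses none of the Kakeya results above. Its inputs are the planar theorem of Ren and Wang, the asymmetric Balog--Szemer\'edi--Gowers theorem, and the point-to-set principle.

\subsection{A sketch of the proof}
Throughout, $n=d-1$ and $\eps=1-s$. A line $\ell=(a,V)\in\RR^{2n}$ meets the horizontal hyperplane at height $t$ in the point $X=a+tV$. Let $\beta$ be the dimension of the set of lines through a typical point of $E$. We must show that $\beta\leq n\eps/2$.

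\medskip\noindent{\bf Step 1: Self-similarity and sum-product estimates.}\\
In Sections \ref{secDisc} and \ref{secMulti} we discretize using Kolmogorov complexity, and zoom in until all relevant dimensions are the same at every scale. The zooming follows the local entropy method of Hochman and Shmerkin \cite{HS}, and it replaces the extremal families of \cite{WZ1}. As in \cite{OS1}, comparing two nearby heights gives a set that is nearly invariant under adding a product of two other sets. Section \ref{secSP} proves sum-product estimates for such sets.

\medskip\noindent{\bf Step 2: Planes and grains.}\\
These estimates give the theorem unless one of two subspaces of $\RR^n$ intervenes. Along the first, $P$, the directions through a point have dimension more than $\eps$ per coordinate. Transverse to the second, $G$, the slices of $E$ have dimension less than $s$ per coordinate. They are fractional versions of the planes and grains of \cite{KLT,WZ1}. In Section \ref{secPlanes} we show that if $P\neq0$ or $G\neq\RR^n$, then that subspace cannot vary linearly with the height at small scales. It follows that $P$ is not a line and $G$ is not a hyperplane.

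\medskip\noindent{\bf Step 3: The second derivative.}\\
In Section \ref{secSecond} we compare three nearby heights. This gives a set that is nearly invariant under adding $(cf'+c'f)v$. Here $c,c'$ are changes of height, $f,f'$ are the corresponding changes of $P$ or $G$, and $v$ is a difference of directions. Theorem \ref{second} says that $f$ must then be a linear function of $c$, contrary to Step 2. Its proof is deferred to Section \ref{secProof}. The main point is that sums of the vectors $cv$ cover an entire ball, and an almost additive function on a ball is almost linear. Bourgain and Gamburd \cite{BG} use a similar dichotomy in their sum-product theorem in $\mathbb C^d$.

\medskip
Section \ref{secSharp} constructs the extremal sets, in every dimension.

\subsection{Theorem \ref{main} versus the full conjecture}
We do not prove Conjecture \ref{conj} for $d\geq7$, and we do not remove stickiness. The restriction on $d$ enters only in Section \ref{secEnd}. For larger $d$, the directions through a point could be too sparse for Theorem \ref{second} and still violate $\beta\leq n\eps/2$. The quotient $G/P$ could also be too large for the argument of Case 3 there.

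\section{Discretization}\label{secDisc}

\subsection{Complexity}
A \emph{model} consists of a set of indices $k$ with an ultrafilter, integers $N=N_k$ tending to infinity along it, and an oracle for each $k$. Every object below is a family indexed by $k$. We suppress the index and take limits along the ultrafilter.

Put $\delta=2^{-N}$. We allow the notation $O(\cdot)$ to hide a factor $\delta^{-o(1)}$. A \emph{point} is a vector or matrix of size $O(1)$. It is \emph{negligible} if its size is at most $\delta^\rho$ for some fixed $\rho>0$; otherwise its size is $\delta^{o(1)}$. Subspaces are points, through their orthogonal projections. We write $z^r$ for the dyadic cube of side about $\delta^r$ containing $z$, and $z_r$ for its corner. Identities between points hold up to $O(\delta)$.

For strings $a,b$ whose length is at most a constant times $N$, let
\[
H(a\mid b)=\lim K(a\mid b)/N,
\]
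where $K$ is Kolmogorov complexity relative to the oracle. Inside $H$, a point $z$ stands for $z^1$. By symmetry of information, $H$ obeys the chain rule and the basic inequalities of Shannon entropy, and we define independence accordingly. If $a$ lies in a list of $\delta^{-o(1)}$ strings enumerable from $b$, then $H(a\mid b)=0$. Giving a string to the oracle amounts to conditioning on it.

A sequence of models has a \emph{limit}. Take the disjoint union of the index sets, and pass to the limit first within each model and then along a nonprincipal ultrafilter on the sequence. Relations between values of $H$ whose errors tend to zero become exact in the limit.

We need a standard counting device; compare \cite{MR}. Fix a countable list of quantities
\[
Q(a)=\max_{Z\in\cZ}K\big(g(a,Z)\mid g'(a,Z)\big),
\]
where $g,g'$ and the finite set $\cZ$ are computable from the oracle. We always include $K(g(a))$ and $K(a\mid g(a))$ for the functions $g$ in use, at all rational scales, and the quantities that define $m$ in \eqref{defm} below. The \emph{typical set} $[a]$ consists of the strings $a'$ that satisfy $Q(a')\leq Q(a)$ for the first $\lfloor\log N\rfloor$ quantities, along with any prescribed decidable relations satisfied by $a$. It can be enumerated from $o(N)$ bits. Three facts follow by counting.
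\begin{enumerate}[label=(T\arabic*)]
\item A set that contains $a$ and is enumerable from $b$ and $o(N)$ bits has at least $\delta^{-H(a\mid b)+o(1)}$ elements.
\item On $[a]$, the function $g$ takes at most $\delta^{-H(g(a))-o(1)}$ values, each at most $\delta^{-H(a\mid g(a))-o(1)}$ times.
\item Given $a,b,c$, there is $a'$ with $(a',b)\in[(a,b)]$ and $H(a'\mid b,c)=H(a\mid b)$. It satisfies $H(g(a',b))=H(g(a,b))$ for each $g$.
\end{enumerate}
For (T3), use (T1) and choose $a'$ of greatest complexity given $(b,c)$; the chain rule turns the defining inequalities into equalities. We call $a'$ a \emph{copy of $a$ over $b$, independent of $c$}.

\subsection{Configurations}
A \emph{configuration} is a pair of points $\ell=(a,V)\in\RR^{2n}$, $t\in\RR$ in some model, such that
\[
H(\ell^r)=H(V^r)=nr\quad\text{and}\quad H(t^r\mid\ell)\geq sr\qquad(0\leq r\leq1).
\]
We put $X=a+tV$. The lower bounds reduce to the following statement.

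\begin{prop}\label{mainProp}
If $n\leq5$, then every configuration satisfies $H(\ell\mid t,X)\leq n\eps/2$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}$\,'$, assuming Proposition \ref{mainProp}]
Let $K_N(z)$ be the complexity of $z$ to $N$ binary places. The point-to-set principle of Lutz and Lutz \cite{LL} states that for every $F\subset\RR^j$, the number $\dim_HF$ is the minimum over oracles of $\sup_{z\in F}\liminf K_N(z)/N$. The same holds for $\dim_PF$, with $\limsup$.

Suppose that $E_k,L_k$ violate the theorem with $\eta=1/k$. Choose an oracle that attains the minimum for $\dim_HE_k$ and for the packing dimension of the non-horizontal lines in $L_k$. Let $V$ be random relative to it, and take $\ell=(a,V)\in L_k$. Choose $(X,t)\in E_k\cap\ell$ with $\liminf K_N(t)/N\geq s-1/k$ relative to the oracle and $\ell$. Finally, choose a very large $N_k$ at which $K_N(X,t)/N\leq\dim_HE_k+1/k$. This produces a configuration, and
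\[
\lim\dim_HE_k\geq H(t,X)=H(t,\ell)-H(\ell\mid t,X)\geq s+n-n\eps/2.
\]
The last expression is the right side of \eqref{bound}, a contradiction.
\end{proof}

\section{Multi-scale structure}\label{secMulti}

\subsection{Fibres}
For a point $z$, a subspace $Z$ and $0\leq a<b\leq1$, let
\[
F_Z(z;a,b)=H\big(z^b\mid z^a,\ Z^{b-a},\ ((z-z_a)\bmod Z)^b\big).
\]
This measures the complexity of $z$ along $Z$ between the scales $\delta^a$ and $\delta^b$. For a family $\cZ$ of subspaces, or a single subspace, put
\begin{equation}\label{defm}
m(z;\cZ)=\sup\Big\{\frac{F_Z(z;a,b)}{b-a}\colon Z\in\cZ,\ 0\leq a<b\leq1\Big\}.
\end{equation}
Neither conditioning nor passing to a copy increases $m$.

\begin{lem}\label{density}
There is a bounded function $e_Z$, the \emph{density} of $Z$, such that $F_Z(z;a,b)\leq\int_a^be_Z$. For fixed $0\leq y<y'\leq1$, the functions $r^{-1}F_Z(z;b+yr,b+y'r)$ converge to $(y'-y)e_Z(b)$ in $L^1(db)$ as $r\to0$.
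\end{lem}
\begin{proof}
By the chain rule, $F_Z$ is subadditive in the interval, and it is at most a constant times the length. The supremum of its sums over partitions of an interval is therefore an absolutely continuous measure $e_Z\,db$. A partition of mesh $r$ refines a given partition outside a set of length at most $Cr$. Hence the sums over all fine partitions approach the supremum. The lemma follows from Lebesgue's differentiation theorem.
\end{proof}

We call $z$ \emph{regular}, of dimension $\lambda(z)$, if $H(z^r)=\lambda(z)r$ for all $r\leq1$. Such a point is not negligible if $\lambda(z)>0$. A subspace $Z$ is \emph{regular} for $z$, with \emph{fibre dimension} $e(Z)=e_z(Z)$, if it is independent of $z$ and $F_Z(z;a,b)=e(Z)(b-a)$ for all $a<b$. If $p$ is independent of $z$ and includes $Z$, then
\begin{equation}\label{profile}
H\big(z^a,(z\bmod Z)^b\mid p\big)=\lambda(z)a+(\lambda(z)-e(Z))(b-a).
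\end{equation}
Regular subspaces will always be jointly independent of $z$. They then satisfy
\begin{equation}\label{supermod}
0\leq e(Z')-e(Z)\leq\dim(Z'/Z)\ \ \text{if }Z\subset Z',\qquad e(Z+Z')+e(Z\cap Z')\geq e(Z)+e(Z').
\end{equation}
The second inequality is the submodularity of $H$. It requires that no nonzero principal angle between $Z$ and $Z'$ be negligible. Note that a negligible change in a subspace affects neither its density nor $m$.

\subsection{Systems}
Let $T$ be a multilinear map known to the oracle. A \emph{system} $(x;v_1,\ldots,v_j)$ with \emph{product} $T$ consists of independent points such that the \emph{sum} $y=x+T(v_1,\ldots,v_j)$ is also independent of $(v_1,\ldots,v_j)$. Then $H(y)=H(x)$, and (T1) shows that
\begin{equation}\label{count}
\text{a fraction $\delta^{o(1)}$ of $[x]\times[v_1]\times\cdots\times[v_j]$ has its sum within $O(\delta)$ of $[y]$.}
\end{equation}
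A system is regular if all its points are.

\begin{lem}\label{diff}
Let $x,a,b$ be independent, and suppose that $y=x+\Phi(a,b)$ is independent of $b$ given $a$. Let $\phi$ be a function of $b$. There is a copy $b'$ of $b$ over $\phi$, independent of $(x,a,b)$ and of any other given data, such that $x+\Phi(a,b)-\Phi(a,b')$ is independent of $(a,b,b')$.
\end{lem}
\begin{proof}
Take $b'$ to be a copy over $(a,y,\phi)$, independent of everything else. Since $b$ is independent of $(a,y)$, the first assertion holds. The point $x'=y-\Phi(a,b')$ is a copy of $x$. So $H(x')=H(x)=H(x\mid a,b,b')=H(x'\mid a,b,b')$.
\end{proof}

\begin{lem}[Zooming]\label{zoom}
Take a system and finitely many subspaces of the spaces containing its points. For almost every $(b_1,\ldots,b_j)$ with $b_0=b_1+\cdots+b_j<1$, there is a regular system with the same product in which these subspaces are regular and known to the oracle. Their fibre dimensions are the densities at $b_0$ for $x$, and at $b_i$ for $v_i$. No value of $m$ increases.

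The same holds for a configuration and almost every $b$, except that $t$ and the subspaces become jointly independent of $\ell$ instead of being given to the oracle.
\end{lem}
\begin{proof}
Let $p$ be the tuple of subspaces. Apply Lemma \ref{diff} to each $v_i$ in turn, with $\phi=v_i^{b_i}$ and with copies independent of $p$. The sum becomes $x+T(v_1-v_1',\ldots,v_j-v_j')=x+O(\delta^{b_0})$. Give the $v_i'$ and $x^{b_0}$ to the oracle. Replace $v_i$ by $\delta^{-b_i}(v_i-v_i')$, replace $x$ by $\delta^{-b_0}(x-x_{b_0})$, and replace $N$ by $rN$ for a small $r$. The result is a system.

The function $H(p^r\mid x^{b_0},v_1^{b_1},\ldots,v_j^{b_j})$ is at most $Cr$ and decreases in each $b_i$. Its drop when $b_1,\ldots,b_j$ all increase by $r$ therefore has integral at most $C'r^2$. This drop bounds the information that $p^r$ carries about the new points. So along a sequence $r\to0$, for almost every $(b_i)$, that information is $o(r)$ and the convergence in Lemma \ref{density} holds for rational $y,y'$. Give $p^r$ to the oracle and take the limit of these models. We have only rescaled and conditioned, so $m$ does not increase.

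For a configuration, give $\ell^b$ to the oracle, replace $\ell$ by $\delta^{-b}(\ell-\ell_b)$, keep $t$, and argue in the same way. The defining properties persist because $V^b$ determines $\ell^b$.
\end{proof}

A \emph{zoom} is anything obtained by repeating this construction and taking limits. Regular points and subspaces keep their dimensions in a zoom, and we make any subspaces that we have named regular without comment. By Lemmas \ref{density} and \ref{zoom},
\begin{equation}\label{attain}
\text{for each family $\cZ$, some zoom has a regular $Z\in\cZ$ with $e_z(Z)=m(z;\cZ)$.}
\end{equation}

In a regular system we may \emph{restrict} $v_i$ to a regular subspace $Z$. Apply Lemma \ref{diff} with $\phi=v_i\bmod Z$, give $v_i'$ to the oracle, and replace $v_i$ by $v_i-v_i'$. We may restrict $x$ to a regular subspace $Z$ containing the range of $T$, by giving $x\bmod Z$ to the oracle. We may also pass to quotients through which $T$ factors. By \eqref{profile}, the point so obtained in a subquotient $Z'/Z$ is regular, of dimension $e(Z')-e(Z)$. Restriction does not increase $m$. For quotients we have the following.

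\begin{lem}\label{lift}
If $z$ and $Z$ are regular, then $m(z\bmod Z;\cZ)+e(Z)\leq m(z;\{Z+S\colon S\in\cZ\})$.
\end{lem}
\begin{proof}
Give $Z$ to the oracle. The chain rule and \eqref{profile} give
\[
F_S(z\bmod Z;b,b+r)+e(Z)r\leq F_{Z+S}(z;b,b+r)+H(S^r\mid z^b)-H(S^r\mid z^{b+r}).
\]
Sum over a partition of mesh $r$. The last two terms contribute at most $H(S^r)\leq Cr$. Now use subadditivity and let $r\to0$.
\end{proof}

Thus a subspace found in a zoom of a subquotient can be realized in a zoom of the original, with at least the corresponding fibre dimension. We use this constantly.

\section{Sum-product estimates}\label{secSP}
All systems in this section are regular. The main result concerns a system $(x;c,v)$ with $x,v\in\RR^n$, $c\in\RR$, $\lambda(c)\geq s$ and product $cv$. For regular $S\subset S'$ put
\[
\beta(S'/S)=e_v(S')-e_v(S),\qquad \Delta(S'/S)=\dim(S'/S)-e_x(S')+e_x(S).
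\]

\begin{prop}\label{abcn}
For regular $S\subset S'$, some zoom has regular subspaces $S\subset S_1\subset S_2\subset S'$ with
\[
\Delta(S_1/S)=0,\qquad \beta(S'/S_2)=0,\qquad(\beta+\Delta)(S_2/S_1)\leq\eps\dim(S_2/S_1).
\]
\end{prop}

We begin with three lemmas. The kernel and image of a matrix are always taken after discarding its negligible singular values.

\begin{lem}\label{element}
In a system $(x;u,v)$, let $J$ and $S$ be the kernel and image of $T(u,\cdot)$. Then $m(x;S)+m(v;J)\geq\lambda(v)$. In particular, if the product is $cv$ with $c$ scalar and $v$ not negligible, then $m(x;\RR v)\geq\lambda(c)$.
\end{lem}
\begin{proof}
For small $\rho>0$, the points $u,y$ determine $S$ and $x\bmod S$ to precision $\delta^\rho$. Hence
\[
F_S(x;0,\rho)\geq H(x^\rho\mid u,y)=H(T(u,v)^\rho\mid u)\geq\lambda(v)\rho-F_J(v;0,\rho).\qedhere
\]
\end{proof}

\begin{lem}\label{abc}
Let $(x;c,v)$ consist of scalars, with product $cv$ and $\lambda(c),\lambda(v)>0$. Then $\lambda(x)\geq\min\{1,\lambda(c)+\lambda(v)\}$.
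\end{lem}
\begin{proof}
A $(\delta,\gamma,C)$-set is a set of $\delta$-cubes of which at most a fraction $Cr^\gamma$ meets any ball of radius $r\geq\delta$. We use \cite[Theorem 4.1]{RW}. Let $0<\gamma\leq2$ and $0<\sigma\leq1$. Suppose that each square of a planar $(\delta,\gamma,\delta^{-o(1)})$-set meets about $M$ dyadic $\delta$-tubes that form a $(\delta,\sigma,\delta^{-o(1)})$-set. Then there are at least $M\delta^{-\min\{\gamma,(\gamma+\sigma)/2,1\}+o(1)}$ tubes in total.

By (T2) and \eqref{count}, this applies to a subset of $[x]\times[v]$ of density $\delta^{o(1)}$, with $\gamma=\lambda(x)+\lambda(v)$, $\sigma=\lambda(c)$ and $M=\delta^{-\sigma+o(1)}$. The tubes are indexed by $[c]\times[y]$. Hence $\lambda(x)\geq\min\{\gamma,(\gamma+\sigma)/2,1\}$, which gives the claim.
\end{proof}

We call a regular point $v$ \emph{large} if $m(v;\hyps)<\lambda(v)-\eps$. Quotients of large points are large. Suppose that $v$ is large and $\lambda(c)\geq s$. By (T2), there is $e>\eps$ such that every slab of width $r\geq\delta$ contains a fraction $O(r^e)$ of $[v]$. Every interval of length $r$ contains a fraction $O(r^s)$ of $[c]$. Draw $\mathbf c,\mathbf v$ independently from subsets of these sets of density $\delta^{o(1)}$. The usual Cauchy--Schwarz bound for bilinear exponential sums gives
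\begin{equation}\label{decay}
\big|\mathbb E\exp(i\,\mathbf c\,\xi\cdot\mathbf v)\big|=O(|\xi|^{-\theta})\quad\text{for }1\leq|\xi|\leq\delta^{-1},\qquad\theta=(s+e-1)/2>0.
\end{equation}

\begin{lem}\label{fourier}
Let $(x;c,v)$ have product $cv$, with $x,v\in\RR^j$. If $\lambda(c)\geq s$ and $v$ is large, then $\lambda(x)=j$.
\end{lem}
\begin{proof}
Let $\mu,\nu$ be the counting measures on $[x]$ and $[y]$. By \eqref{count} and Fourier inversion,
\[
\delta^{-\lambda(x)+o(1)}\leq\delta^j\int_{|\xi|\leq1/\delta}|\hat\mu(\xi)\hat\nu(\xi)|\,\big|\mathbb E\exp(i\,\mathbf c\,\xi\cdot\mathbf v)\big|\,d\xi.
\]
By \eqref{decay} and Plancherel, the region $|\xi|\geq\delta^{-r}$ contributes $O(\delta^{r\theta-\lambda(x)})$. The rest contributes $O(\delta^{j-jr-2\lambda(x)})$. If $\lambda(x)<j$, a small $r>0$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{abcn}]
We induct on $j=\dim(S'/S)$, and write $S=0$ for brevity. If some zoom has a line with $\Delta=0$, or a one-dimensional quotient with $\beta=0$, remove it and apply the inductive hypothesis. Assume that neither happens. We show that $(\beta+\Delta)(S')\leq j\eps$. By Lemma \ref{abc}, every one-dimensional subquotient has $\beta=0$, $\Delta=0$ or $\beta+\Delta\leq\eps$. This settles $j=1$.

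Lemma \ref{element} gives a line $R$ with $\Delta(R)\leq\eps$. The inductive hypothesis for $S'/R$ gives $R'\supset R$ with $\Delta(R')\leq\eps$ and $(\beta+\Delta)(S'/R')\leq\eps\dim(S'/R')$. If $R'\neq S'$, apply the hypothesis to $R'$ as well. It gives $R''\subset R'$ with $(\beta+\Delta)(R'')\leq\eps\dim R''$ and $\beta(R'/R'')=0$. Since $\Delta(R'/R'')\leq\eps$, we are done. So we may assume that $\Delta(S')\leq\eps$.

Dually, Lemma \ref{fourier} gives a hyperplane $R$ with $\beta(S'/R)\leq\eps$. The hypothesis for $R$ gives $R'\subset R$ with $\beta(S'/R')\leq\eps$ and $(\beta+\Delta)(R')\leq\eps\dim R'$. If $R'\neq0$, the hypothesis for $S'/R'$ finishes the proof in the same way. Otherwise $\beta(S')\leq\eps$, and $(\beta+\Delta)(S')\leq2\eps\leq j\eps$.
\end{proof}

We need one more estimate. Given a regular point $u$ with $\lambda(u)\geq s$, let $k$ be least such that $m(u;k\text{-planes})\geq s$. After zooming and restricting, $u$ lies in a $k$-dimensional space $U$, with $\lambda(u)\geq s>m(u;\hyps)$. We then call $u$ \emph{reduced}.

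\begin{lem}\label{flag}
Let $(x;u,v)$ be a system with $u$ reduced, let $e>0$, and put $D=\min\{s+ke,\,1+(k-1)e\}$.
\begin{enumerate}[label=(\alph*)]
\item If $x\in U$, $v$ is a scalar with $\lambda(v)=e$, and the product is $vu$, then $\lambda(x)\geq D$.
\item If $v\in U$, $x$ is a scalar with $\lambda(x)=1-e$, and the product is $u\cdot v$, then $k-\lambda(v)\geq D$.
\end{enumerate}
\end{lem}
\begin{proof}
We build a regular flag $0=U_0\subset\cdots\subset U_k=U$. Since $u$ is reduced, $u\bmod U_{i-1}$ is not negligible. Put $U_i=U_{i-1}+\RR u$, and zoom. By Lemma \ref{element} we can choose the zoom so that $a_i\geq e$, where
\[
a_i=e_x(U_i)-e_x(U_{i-1})\ \text{ in (a)},\qquad a_i=1-e_v(U_{i-1}^\perp)+e_v(U_i^\perp)\ \text{ in (b)}.
\]
In (a) we apply that lemma modulo $U_{i-1}$, and in (b) after restricting $v$ to $U_{i-1}^\perp$.

Let $\sigma_i=e_u(U_i)-e_u(U_{i-1})$. Together with $a_i\geq e$, Lemma \ref{abc} for the $i$-th subquotient gives $a_i\geq\min\{1,\sigma_i+e\}$ in both cases. Since $\sum\sigma_i\geq s$, we obtain $\sum a_i\geq D$.
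\end{proof}

\section{Planes and grains}\label{secPlanes}
We return to configurations, and use $(X,V)$ as orthonormal coordinates on $\RR^{2n}$. For subspaces $S,S'\subset\RR^n$, write
\[
[S,S']=\{X\in S,\ V\in S'\}.
\]
After zooming, $[0,\RR^n]$ is regular and $\beta:=e[0,\RR^n]$ is at least the original value of $H(\ell\mid t,X)$. So it suffices to bound $\beta$. Since $V$ determines $\ell$ at every scale, each regular subspace satisfies
\begin{equation}\label{wolff}
e(Z)\leq\operatorname{rank}(V|_Z).
\end{equation}

\subsection{The first derivative}
Let $p$ consist of $t$ and some of the named subspaces. Since $H(p^r)\geq sr$, the set where $\frac{d}{dr}H(p^r)\geq s$ has positive measure in every neighbourhood of $0$. Let $\tau$ be a small density point of this set, and put $h=\delta^\tau$. Let $p'$ be a copy of $p$ over $(p^\tau,\ell)$, independent of all named data. If a regular subspace $Z$ is a Lipschitz function of $p$, then its copy $Z'$ is regular with the same fibre dimension.

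Write $t'=t+hc$, and write $Z'$ as the graph of $hu_Z\colon Z\to Z^\perp$. For a subspace $S\subset\RR^n$ we write $f_S$ instead of $u_S$. The \emph{increment} $u$ consists of $c$ and these maps for the subspaces in $p$. We regard it as a point in the model with $N$ replaced by $\tau N$ and with the named data given to the oracle. Its density is at least $s$ on a set that has positive measure in every neighbourhood of $0$. For $S\subset S'$, direct calculation gives
\begin{equation}\label{formula}
u_{[S,S']}(X,V)=\big(f_SX-cV\bmod S,\ \ f_{S'}V\big).
\end{equation}

\begin{lem}\label{first}
For each such $Z$ there is a system $(x;u,v)$ with $v\in Z$, $x\in\RR^{2n}/Z$ and product $u_Zv$. The points $v$ and $x$ are regular. Named subspaces $Z_0\subset Z\subset Z_1$ satisfy $e_v(Z_0)=e(Z_0)$ and $e_x(Z_1/Z)=e(Z_1)-e(Z)$. For every family $\cZ$,
\[
m(v;\cZ)\leq m(\ell;\cZ),\qquad m(x;\cZ)\leq m(\ell;Z+\cZ)-e(Z).
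\]
\end{lem}
\begin{proof}
Let $v$ and $q$ be the components of $\ell$ in $Z$ and $Z^\perp$. Give $q^\tau$ to the oracle, and put $x=h^{-1}(q-q_\tau)$. By \eqref{profile}, $x$ and $v$ are independent and have the stated dimensions, and $u$ is independent of both.

The point $y=x-u_Zv$ records $\ell\bmod Z'$ between the scales $h$ and $h^2$. Hence $H(y\mid u)\leq n-e(Z')=H(x)=H(y\mid u,v)$, so $y$ is independent of $v$ given $u$. Apply Lemma \ref{diff} to $v$ with $\phi$ constant, give the copy to the oracle, and change the sign of $v$. The bounds on $m$ follow from the definition and Lemma \ref{lift}.
\end{proof}

We call this the \emph{system of $Z$}. The densities of $u$ are the same in all these systems, because the data given to the oracle are independent of $u$.

\subsection{The extremal subspaces}
We make four successive choices, each among all zooms of the current configuration. The extrema are attained, because limits of zooms are zooms.

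First choose a regular $[G,\RR^n]$ maximizing $e[G,\RR^n]-s\dim G$, with $\dim G$ as large as possible. Then choose a regular $[0,P]$ maximizing $e[0,P]-\eps\dim P$, with $\dim P$ as small as possible. In every further zoom,
\begin{align}
e[G,\RR^n]-e[S,\RR^n]&\geq s\dim(G/S)&&(S\subset G),\tag{G1}\\
e[S,\RR^n]-e[G,\RR^n]&<s\dim(S/G)&&(S\supsetneq G),\tag{G2}\\
e[0,P]-e[0,S]&>\eps\dim(P/S)&&(S\subsetneq P),\tag{P1}\\
e[0,S]-e[0,P]&\leq\eps\dim(S/P)&&(S\supset P).\tag{P2}
\end{align}
By \eqref{attain} these are bounds on $m$, so they pass to the systems of Lemma \ref{first}.

The system of $[0,\RR^n]$, with $p=t$, has product $-cv$. Zoom so that $\lambda(c)\geq s$. By Lemma \ref{element} and (G2), $v\bmod G$ has dimension zero. By (P1), the restriction of $v$ to $P$ is large, so Lemma \ref{fourier} applies to it. Therefore
\begin{equation}\label{PG}
e[0,G]=\beta,\qquad e[P,\RR^n]=\beta+\dim P.
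\end{equation}
After a negligible change of $P$ and a zoom, \eqref{supermod} gives $e[0,P\cap G]\geq e[0,P]$. Hence $P\subset G$.

Next choose a regular $\hat Z\supset[0,P]$ of greatest dimension with $e(\hat Z)=e[0,P]+\dim(\hat Z/[0,P])$. Finally choose a regular $\check Z\subset[G,\RR^n]$ of least dimension with $e(\check Z)=e[G,\RR^n]$. From now on $p=(t,P,G,\hat Z,\check Z)$.

The following holds in every regular zoom of the corresponding system, also after restricting $u$:
\begin{equation}\label{closed}
\begin{gathered}
\text{if $u_{\hat Z}$ vanishes on $[0,P]$, then it is negligible;}\\
\text{if $u_{\check Z}$ takes values in $[G,\RR^n]/\check Z$, then it is negligible.}
\end{gathered}
\end{equation}
Indeed, in the first case Lemma \ref{element} gives $m(x;S)=\dim S$ for the image $S$, which could then be added to $\hat Z$. In the second it gives $m(v;J)=\lambda(v)$ for the kernel $J$, which could then replace $\check Z$.

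\begin{lem}\label{rigid}
We have $m(u;\{c=0\})=0$. Thus $\lambda(c)=\lambda(u)$ in every regular zoom or restriction.
\end{lem}
\begin{proof}
Order the components of $u$ as $c,f_P,f_G,u_{\hat Z},u_{\check Z}$. If the lemma fails, then one of the last four has positive density, at a positive measure set of scales, on the subspace where the earlier ones vanish. Zoom the corresponding system at such a scale, and restrict $u$ to that subspace. The component is then not negligible.

For $f_P$, the product maps $[0,P]$ into $[0,\RR^n]/[0,P]$, and Lemma \ref{element} contradicts (P1) and (P2). For $f_G$, the product is $(X,V)\mapsto f_GX$, and the same lemma contradicts (G1) and (G2). The last two cases contradict \eqref{closed}.
\end{proof}

\subsection{The planes and grains do not move linearly}
A matrix $f$ that is a linear function of $u$ is \emph{tame} if $m(u;\cZ)\geq s$, where $\cZ$ is the family of subspaces $\{f=cA\}$ and $A$ is an arbitrary matrix. In that case any of the systems above can be zoomed and restricted so that $f=cA$ and $\lambda(c)\geq s$. Lemma \ref{rigid} ensures that $A=O(1)$.

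\begin{prop}\label{wild}
Let $\tau$ be sufficiently small. If $P\neq0$, then $f_P$ is not tame. If $G\neq\RR^n$, then $f_G$ is not tame.
\end{prop}
\begin{proof}
Let $Z=\hat Z$ in the first case and $Z=\check Z$ in the second. Put $j=\dim(\hat Z/[0,P])$ or $j=\dim G$, respectively. The map $a+tV$ has rank at most $j$ on $Z$, while $e(Z)>j$ by (P1) or (G2). By \eqref{wolff}, $V$ has rank greater than $j$ on $Z$. So some minor of order $j+1$ of $(a+\zeta V)|_Z$ is a polynomial $\chi(\zeta)$ that vanishes at $t$ and whose leading coefficient is not negligible.

Let $i\geq1$ be least such that $\chi^{(i)}(t)$ is not negligible. Then $t$ is within $\delta^\rho$, for some $\rho>0$, of a root of $\chi^{(i-1)}$ at which the derivative has size $\delta^{o(1)}$. Hence $H(t^r\mid Z^r)=0$ for $r\leq\rho$. If $2\tau\leq\rho$, then $u_Z$ determines $c$ at every scale, and Lemma \ref{rigid} gives
\begin{equation}\label{moves}
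m(u;\{u_Z=0\})=0.
\end{equation}

Suppose that $f_P$ is tame, and arrange that $f_P=cA$ in the system of $\hat Z$. By \eqref{formula}, $u_{\hat Z}=cB$ on $[0,P]$, where $B$ is known to the oracle. The restriction of $v$ to $[0,P]$ is large, so by Lemma \ref{fourier} the image of $B$ has full fibre dimension. As $\hat Z$ is maximal, $B$ is negligible. Now \eqref{closed} contradicts \eqref{moves}.

Suppose that $f_G$ is tame. In the system of $\check Z$ we similarly arrange that $u_{\check Z}=cB$ modulo $[G,\RR^n]$. If $B$ were not negligible, then $Bv$ would not be negligible either, because $\check Z$ is minimal. Lemma \ref{element} would then contradict (G2). So again \eqref{closed} contradicts \eqref{moves}.
\end{proof}

\begin{cor}\label{rankone}
We have $\dim P\neq1$ and $\dim G\neq n-1$.
\end{cor}
\begin{proof}
Suppose that $\dim P=1$. In the system of $[0,P]$, the point $v$ is a scalar of dimension $e>\eps$, and the product is $v(-c,f_P)$. Zoom and restrict until $(-c,f_P)$ is reduced, and restrict $x$ to its space $U$. By (P2), applied to $U\cap\{c=0\}$, we have $\lambda(x)\leq1+(k-1)\eps$. Lemma \ref{flag}(a) gives $\lambda(x)\geq1+(k-1)e$. Hence $k=1$ and $f_P$ is tame, a contradiction.

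Suppose that $\dim G=n-1$. In the system of $[G,\RR^n]$, the point $x$ is a scalar of dimension $1-e$ with $e>\eps$. Reduce the functional $u_{[G,\RR^n]}$, and project $v$ to its space $U$. The functionals in $U\cap\{c=0\}$ depend only on $X$, so (G1) gives $k-\lambda(v)\leq1+(k-1)\eps$. Lemma \ref{flag}(b) forces $k=1$, and $f_G$ is tame.
\end{proof}

\section{The second derivative}\label{secSecond}
Our remaining tool is the following theorem, which is proved in Section \ref{secProof}. Call a regular point $w$ \emph{small} if $m(w;\lines)<s$.

\begin{thm}\label{second}
Let $(w;u,u',v)$ be a regular system with product $(cf'+c'f)v$. Here $u=(c,f)$ and $u'=(c',f')$ each consist of a scalar and a matrix. Suppose that $\lambda(u),\lambda(u')\geq s$ and $m(u;\{c=0\})=m(u';\{c'=0\})=0$. Suppose also that one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item $v$ is large and $w$ is small.
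\item $v$ is a scalar with $\lambda(v)>\eps/2$, and $w$ is small.
\item $v$ is large, and $w$ is a scalar with $\lambda(w)<1-\eps/2$.
\end{enumerate}
Then $f$ or $f'$ is tame.
\end{thm}

\subsection{Comparing three heights}
Let $u,u'$ be the increments of two independent copies $p',p''$. Let $S\subset S'$, where each is $P$ or $G$. Put $f=f_{S'}|_S$, which equals $f_S\bmod S'$, and define $f'$ from $u'$ in the same way.

\begin{lem}\label{three}
There is a system $(w;u,u',v)$ with $v\in S$, $w\in\RR^n/S'$ and product $(cf'+c'f)v$, after translating $u$ by a point known to the oracle. The point $v$ has the properties in Lemma \ref{first} for $Z=[0,S]$, and $w$ has those of $x$ for $Z=[S',\RR^n]$.
\end{lem}
\begin{proof}
Put $Z_1=[0,S]$ and $Z_2=[S',\RR^n]$. Give $(\ell\bmod Z_1)^\tau$ and $(\ell\bmod Z_2)^{2\tau}$ to the oracle. Split $\ell$ orthogonally along $Z_1\subset Z_2$, and subtract the known truncations. Write the three components as $v,hx,h^2w$. By \eqref{profile}, the points $v,x,w,u,u'$ are independent.

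The subspace $Z_1$ and its copies lie within $O(h^2)$ of $Z_2$ and its copies. Thus $\ell\bmod Z_1'$ is recorded between the scales $h$ and $h^2$ by $x-u_{Z_1}v$, together with data in the oracle. Likewise $\ell\bmod Z_2''$ is recorded between $h^2$ and $h^3$ by $w-u'_{Z_2}x-Bv$, where $B=O(1)$ depends on $p''$. As in Lemma \ref{first}, the first expression is independent of $v$ given $u$, and the second is independent of $(u,x,v)$ given $p''$.

Apply Lemma \ref{diff} with $b=(u,x,v)$ and $\phi=(u,x-u_{Z_1}v)$. The resulting copy $\tilde v$ is independent of all the earlier points, and the new sum is
\[
w-(u'_{Z_2}u_{Z_1}+B)(v-\tilde v).
\]
Apply Lemma \ref{diff} again, with $b=u$ and $\phi$ constant; this cancels $B$. Give $\tilde v$ and the copy of $u$ to the oracle. Finally, \eqref{formula} gives $-u'_{Z_2}u_{Z_1}=cf'+c'f$.
\end{proof}

By the choice of $\tau$, we may zoom this system so that $\lambda(u),\lambda(u')\geq s$. Proposition \ref{wild} applies to either increment.

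\subsection{Proof of Proposition \ref{mainProp}}\label{secEnd}
Suppose that $n\leq5$ and $\beta>n\eps/2$.

If $P=0$ and $G=\RR^n$, apply Proposition \ref{abcn} to the system of $[0,\RR^n]$, in which $\beta(\RR^n)=\Delta(\RR^n)=\beta$. By (P2) and (G1), we have $\beta(S_1)\leq\eps\dim S_1$ and $\Delta(\RR^n/S_2)\leq\eps\dim(\RR^n/S_2)$. So $2\beta\leq n\eps$, a contradiction.

Three cases remain. In the first two we use that $n\leq5$ implies
\begin{equation}\label{room}
\beta>(j-\tfrac12)\eps\qquad\text{for all }j\leq n-2.
\end{equation}
Note also that the \emph{shear} $(f,f')\mapsto(f-cA,f'+c'A)$ preserves both the product in Lemma \ref{three} and tameness.

\medskip\noindent{\bf Case 1: $P=0$ and $G\neq\RR^n$.}\\
By Corollary \ref{rankone}, $\dim G\leq n-2$. Use Lemma \ref{three} with $S=S'=G$. Then $w$ is small by (G2), and $\lambda(v)=\beta$ by \eqref{PG}. Suppose that $f$ and $f'$ vanish on a regular subspace $J\subsetneq G$; initially $J=0$. We show how to enlarge $J$.

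By (P2) and \eqref{room}, the inequality
\[
e_v(J')-e_v(J)>\big(\dim(J'/J)-\tfrac12\big)\eps
\]
holds for $J'=G$. Among all zooms, choose $J'\supsetneq J$ of least dimension for which it holds. The point obtained from $v$ in $J'/J$ is either a scalar of dimension greater than $\eps/2$, or else it is large, by minimality. Theorem \ref{second} applies to this subquotient.

After a zoom, a restriction and a shear, we may therefore assume that one of $f,f'$, say $f$, vanishes on $J'$, while still $\lambda(u),\lambda(u')\geq s$. The product on $J'$ is now $cf'v$. If $f'|_{J'}$ were not negligible, we could give $u'$ to the oracle, and Lemma \ref{element} would contradict the smallness of $w$. So $f'|_{J'}$ has dimension zero, and a restriction makes it vanish without changing $\lambda(u')$.

Repeating this, we reach $J=G$. Then $f_G$ is tame, contrary to Proposition \ref{wild}.

\medskip\noindent{\bf Case 2: $P\neq0$ and $G=\RR^n$.}\\
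Now $\dim(\RR^n/P)\leq n-2$. Use Lemma \ref{three} with $S=S'=P$, so that $v$ is large. Define $\Delta$ from $w$ as in Section \ref{secSP}; then $\Delta(\RR^n/P)=\beta$ by \eqref{PG}. Suppose that $f$ and $f'$ take values in a regular subspace $Y\neq0$; initially $Y=\RR^n/P$.

By (G1) and \eqref{room}, the inequality
\[
\Delta(Y/Y')>\big(\dim(Y/Y')-\tfrac12\big)\eps
\]
holds for $Y'=0$. Among all zooms, choose $Y'\subsetneq Y$ of greatest dimension for which it holds. The point obtained from $w$ in $Y/Y'$ is either a scalar of dimension less than $1-\eps/2$, or else it is small.

As before, Theorem \ref{second} lets us assume that $f\bmod Y'=0$. Then $f'\bmod Y'$ is negligible: use Lemma \ref{fourier} in the scalar case and Lemma \ref{element} in the other. So we may replace $Y$ by $Y'$. Eventually $Y=0$ and $f_P$ is tame, a contradiction.

\medskip\noindent{\bf Case 3: $P\neq0$ and $G\neq\RR^n$.}\\
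Use Lemma \ref{three} with $S=P$ and $S'=G$. By Theorem \ref{second}(i), we may assume that $f=f_P\bmod G$ is tame. If $P=G$, this contradicts Proposition \ref{wild}. Otherwise Corollary \ref{rankone} leaves only
\[
n=5,\qquad\dim P=2,\qquad\dim G=3.
\]

We first show that $f$ vanishes. Arrange that $f=cA$ in the system of $[0,P]$. By \eqref{formula}, the product takes values in $Z_A/[0,P]$, where
\[
Z_A=\{X\in P,\ V+AX\in G\}.
\]
Modulo $[0,G]$ the product is $-cv$. So Lemma \ref{fourier} and \eqref{PG} give a zoom of the configuration with a regular subspace $Z_A$ satisfying $e(Z_A)=\beta+2$. Here $A=O(1)$, since otherwise $X$ would have rank at most one on $Z_A$.

Form the increments afresh in this configuration. We have $e[P,\RR^n]=e(Z_A)$. Lemma \ref{element}, applied modulo $Z_A$, and (P1) show that $f-cA$ is negligible in every regular zoom. The same holds for $f'-c'A$. So the product in Lemma \ref{three} becomes $2cc'Av$. As $v$ is large and $w$ is small, $A$ is negligible. We may thus assume that $e[P,G]=\beta+2$, and that $f=0$ in every regular zoom.

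Now consider the system of $[P,G]$, zoomed so that $\lambda(u)\geq s$. Its product is
\[
(X,V)\mapsto(f_PX-cV\bmod P,\ f_GV).
\]
Since $f=0$, the matrix $f_P$ maps $P$ to the line $G/P$, and $f_G$ vanishes on $P$. Neither is negligible, by Proposition \ref{wild}. The kernel of the product is therefore $[\Lambda,P]$, where $\Lambda$ is the line $\ker f_P$. Its image lies in $[G,\RR^n]/[P,G]$, whose fibre dimension is at most $(\beta+3)-(\beta+2)=1$. By Lemma \ref{element},
\begin{equation}\label{kernel}
m(v;[\Lambda,P])\geq\beta+1.
\end{equation}
Hence a zoom of the configuration has a line $\Lambda_0\subset P$ with $e[\Lambda_0,P]=\beta+1$.

Repeat the last paragraph in this zoom. The angle between $\Lambda$ and $\Lambda_0$ must be negligible. Otherwise \eqref{kernel} and \eqref{supermod}, applied to $v$, would give $e[P,P]\geq\beta+2>2$, contrary to \eqref{wolff}. So we may zoom the system of $[0,P]$ and restrict $u$ until $\lambda(u)\geq s$, $f=0$ and $f_P\Lambda_0=0$.

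Pass to the subquotient with $v\in P/\Lambda_0$ and $x\in[P,G]/[\Lambda_0,P]$. There $v$ is a scalar with $\lambda(v)>\eps$, the product is $v(-c,f_P)$, and $\lambda(x)=1$. Reduce $(-c,f_P)$. Lemma \ref{flag}(a) excludes $k=2$, so $f_P$ is tame. This contradiction completes the proof. \qed

\section{Proof of Theorem \ref{second}}\label{secProof}
Put $z(u,v)=(cv,fv)$. For $z=(z_1,z_2)$, put $u'\cdot z=f'z_1+c'z_2$. The product is then $u'\cdot z(u,v)$. If $z$ is \emph{vertical}, meaning that $z_1=0$, then $u'\cdot z=c'z_2$ runs through an $s$-dimensional subset of a line. So when $w$ is small, sums of the vectors $z(u,v)$ should contain no nontrivial vertical vector.

\subsection{The scalar cases}
We first factor the system. Apply Lemma \ref{diff} to $b=(u,v)$ with $\phi$ constant. Apply it again to the pair of copies, and continue doubling. We obtain arbitrarily many independent copies $(u_i,v_i)$, and signs, with the following property. If $x_l=\sum_{i\leq l}\pm z(u_i,v_i)$, then $w+u'\cdot x_l$ is a copy of $w$ or of the original sum. It therefore has complexity $H(w)$, and so $(w;u',x_l)$ is a system.

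The information that $x_l$ carries about $(u_l,v_l)$ is $H(x_l)-H(x_{l-1})$. These differences have bounded sum, so we can make one of them arbitrarily small. In a limit model we obtain a point $x$ and two systems,
\[
(x;u,v)\ \text{ with product }\pm z(u,v),\qquad (w;u',x)\ \text{ with product }u'\cdot x.
\]
Here $(u,v)$ has been replaced by a copy. Its dimensions are unchanged, and no value of $m$ has increased.

In case (ii), reduce $u$ before making this construction, so that $x\in U$. If $k=1$, then $f$ is tame. If $k\geq2$, then Lemma \ref{flag}(a) gives $\lambda(x)>1$ in every regular zoom of the first system. Thus $H(x)>1$. The vertical subspace $U_0\subset U$ has codimension one, so $m(x;U_0)>0$. Zoom the second system and restrict $x$ to $U_0$. Lemma \ref{element} gives $m(w;\lines)\geq s$, a contradiction.

In case (iii), let $v\in\RR^j$, so that $x\in\RR^{j+1}$. By Lemma \ref{fourier}, the first $j$ coordinates of $x$ have full dimension in every regular zoom of the first system. Thus $H(x)\geq j$. Zoom the second system so that $\lambda(x)\geq j$, reduce $u'$, and project $x$ to its space. Then $k-\lambda(x)\leq1$. Lemma \ref{flag}(b), with $e>\eps/2$, forces $k=1$. So $f'$ is tame.

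\subsection{A relation that holds for all pairs}
In case (i) we will find only a single vertical vector. We therefore need a relation that holds for all pairs $(u,v)$ in a large product set, not only for typical pairs.

Call a subset of a probability space \emph{dense} if it has measure $\delta^{o(1)}$. An \emph{approximate group} is a symmetric set $\Gamma$, containing a ball of radius $\delta^{1+o(1)}$ about $0$, such that $2\Gamma=\Gamma+\Gamma$ is covered by $\delta^{-o(1)}$ translates of $\Gamma$.

\begin{lem}\label{uniform}
Let $\mathbf a,\mathbf b$ be independent random vectors of size $O(1)$. Suppose that a bilinear product $\mathbf a\mathbf b$ lies in an approximate group $\Gamma$ with probability $\delta^{o(1)}$. Let $\eta>0$. There is an approximate group $\Gamma'$ containing $\mathbf a$ with probability $\delta^{o(1)}$, and a dense set of values $b$, such that each set $\Gamma'b$ is covered by $O(\delta^{-\eta})$ translates of $\Gamma$.
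\end{lem}
\begin{proof}
Choose $\pi=\delta^{o(1)}$ so that $\mathcal A_0=\{a\colon\mathbb P(a\mathbf b\in\Gamma)\geq\pi\}$ is dense. Let $\Gamma_0$ be a ball about $0$ containing all values of $\mathbf a$. Suppose that we have a dense set $\mathcal A_i\subset\mathcal A_0\cap\Gamma_i$. Call $b$ good if $ab\in\Gamma$ for at least a fraction $\pi/2$ of the $a\in\mathcal A_i$. The good $b$ have probability at least $\pi/2$.

Put $\Gamma_i(b)=\{a\in\Gamma_i\colon ab\in2\Gamma\}$. If some good $b$ has $|\Gamma_i(b)|<\delta^\eta|\Gamma_i|$, put $\Gamma_{i+1}=\Gamma_i(b)$ and $\mathcal A_{i+1}=\{a\in\mathcal A_i\colon ab\in\Gamma\}$. By volume, this stops after boundedly many steps. Let $\Gamma'$ be the last set. It is an approximate group: for each chosen $b$, cover $4\Gamma$ by translates of $\Gamma$, and split $2\Gamma'$ accordingly.

For good $b$, take a maximal disjoint family of translates of $\Gamma'(b)$ by elements of $\Gamma'$. It has $O(\delta^{-\eta})$ members, and the corresponding translates of $2\Gamma'(b)$ cover $\Gamma'$. Hence $O(\delta^{-\eta})$ translates of $4\Gamma$ cover $\Gamma'b$.
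\end{proof}

We use the asymmetric Balog--Szemer\'edi--Gowers theorem \cite[Theorem 2.35 and Corollary 2.36]{TV} in the following form. Let $\mathcal W,\mathcal B$ be subsets of an abelian group, of size at most a fixed power of $1/\delta$, with additive energy at least $\delta^{o(1)}|\mathcal W||\mathcal B|^2$. Then there is a finite symmetric set $\Gamma$, with $2\Gamma$ covered by $\delta^{-o(1)}$ translates of $\Gamma$, such that some translate of $\Gamma$ contains $\delta^{o(1)}|\mathcal B|$ points of $\mathcal B$ and some translate contains $\delta^{o(1)}|\Gamma|$ points of $\mathcal W$.

\subsection{Case (i)}
Give the typical sets their uniform measures, and fix a small $\eta>0$.

\medskip\noindent{\bf Step 1: An approximate group.}\\
Round to the lattice of spacing $\delta$, and sort the values of the product dyadically by their number of representations. By \eqref{count} and Cauchy--Schwarz, one class $\mathcal B$ is hit with probability $\delta^{o(1)}$ and has large additive energy with $\mathcal W=[w]$. Let $\Gamma$ be the resulting set.

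A $\delta$-tube contains $O(\delta^{-\sigma})$ points of $[w]$, where $\sigma=m(w;\lines)<s$. Hence $\Gamma$ meets at least $\delta^{\sigma+o(1)}|\Gamma|$ disjoint tubes in any given direction. Since $|2\Gamma|=O(|\Gamma|)$, it follows that
\begin{equation}\label{tube}
\text{each $\delta$-tube contains $O(\delta^{-\sigma})$ points of $\Gamma$.}
\end{equation}

The product lies in a translate of $\Gamma$ with probability $\delta^{o(1)}$. By Cauchy--Schwarz, after subtracting a suitable element from $[v]$, it lies within $O(\delta)$ of $2\Gamma$ with probability $\delta^{o(1)}$. Rename this neighbourhood $\Gamma$. Then \eqref{tube} still holds, counting $\delta$-cubes.

Apply Lemma \ref{uniform} with $\mathbf a=cf'+c'f$ and $\mathbf b=v$. Apply it again to the resulting approximate group of matrices, with $\mathbf a=u'$ and $\mathbf b=u$. We obtain dense sets $\mathcal U',\mathcal U,\mathcal V$ of values of $u',u,v$ such that
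\begin{equation}\label{allpairs}
\mathcal U'\cdot z(u,v)\ \text{ is covered by $O(\delta^{-2\eta})$ translates of $\Gamma$, for all }u\in\mathcal U,\ v\in\mathcal V.
\end{equation}

\medskip\noindent{\bf Step 2: Covering a ball.}\\
Let $\mu$ be the law of $cv$ on $\mathcal U\times\mathcal V$. By \eqref{decay}, there is an integer $M$, independent of $\eta$, with
\[
\int_{|\xi|\leq1/\delta}|\xi|\,|\hat\mu(\xi)|^{2M}d\xi=O(1).
\]
Let $\psi$ be a smooth probability density supported in $B(0,\delta^{1-\eta})$, obtained by rescaling a fixed one with $\hat\psi\geq0$. The function with Fourier transform $|\hat\mu|^{2M}\hat\psi$ is at least $\delta^{o(1)}$ at the origin and has gradient $O(1)$. So it is positive on a ball $B$ about $0$ of radius $\delta^{o(1)}$.

Let $\Sigma$ be the set of sums of $M$ differences of vectors $z(u,v)$, with $(u,v)\in\mathcal U\times\mathcal V$. We have shown that for \emph{every} $y\in B$, some $z\in\Sigma$ satisfies $|z_1-y|\leq\delta^{1-\eta}$. Choose one, and put $\varphi(y)=z_2$.

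\medskip\noindent{\bf Step 3: There are no vertical vectors.}\\
Suppose that $z\in\Sigma+\Sigma+\Sigma$ has $|z_1|\leq3\delta^{1-\eta}$, and that $z_2$ is not negligible. On $\mathcal U'$ we have $u'\cdot z=c'z_2+O(\delta^{1-\eta})$. The number $c'$ takes at least $\delta^{-s(1-\eta)+o(1)}$ values that are $\delta^{1-\eta}$-separated. On the other hand, \eqref{allpairs} covers $\mathcal U'\cdot z$ by $O(\delta^{-12M\eta})$ translates of $\Gamma$. So one translate meets some $\delta$-tube in at least $\delta^{-s+C\eta}$ cubes, where $C$ is independent of $\eta$. For small $\eta$ this contradicts \eqref{tube}.

Applying this to a vector $z$ with $|z_2|$ maximal, we find $\rho\in(0,1/2)$ such that every such $z$ has $|z_2|\leq\delta^\rho$.

\medskip\noindent{\bf Step 4: Linearity.}\\
By Step 3, $\varphi(y+y')=\varphi(y)+\varphi(y')+O(\delta^\rho)$ whenever $y,y',y+y'\in B$. Also $\varphi(y)=O(\delta^\rho)$ for $|y|\leq\delta^{1-\eta}$. In particular $\varphi(2^{-i}y)=2^{-i}\varphi(y)+O(\delta^\rho)$. Expand $y$ in binary with respect to an orthogonal basis in $B$, using at most $CN$ terms. We obtain a matrix $A=O(1)$ with $\varphi(y)=Ay+O(\delta^\rho)$ on a smaller ball, still of radius $\delta^{o(1)}$.

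Let $u\in\mathcal U$, and let $v,v'\in\mathcal V$ lie in a sufficiently small ball of radius $\delta^{o(1)}$. Then $z(u,v)-z(u,v')\in\Sigma$, and Step 3 gives
\[
(f-cA)(v-v')=O(\delta^\rho).
\]
We can choose this ball to contain a dense part of $\mathcal V$. Since $v$ is large, that part lies in no slab of negligible width. Hence $f=cA+O(\delta^\rho)$ throughout $\mathcal U$.

So $\delta^{-\rho\lambda(u)+o(1)}$ cubes of side $\delta^\rho$ meet $[u]$ and lie within $O(\delta^\rho)$ of one subspace $\{f=cA\}$. By the definition of the typical set, the family of these subspaces has $m\geq\lambda(u)\geq s$. That is, $f$ is tame. \qed

\section{Sharpness}\label{secSharp}
We repeat Wolff's lattice example \cite{Wo} periodically across scales; compare Orponen and Ren \cite{OR}. Put $\alpha=(1+s)/2$ and $N_0=1$, and define
\[
h_k=kN_{k-1},\qquad M_k=kh_k,\qquad N_k=kM_k,\qquad a_k=\lfloor\alpha h_k\rfloor.
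\]
The \emph{phase} of a binary place $i\in(N_{k-1},N_k]$ is $i/h_k$ modulo one, taken in $(0,1]$. Let $C$ consist of the numbers in $[0,1]$ whose digits of phase greater than $s$ vanish. The free places have lower density $s$, so the set $T=C-\sum_k2^{-a_k}$ has Hausdorff dimension $s$.

For $x\in[0,1)$, let $g_k(x)$ be the part of its binary expansion in the places of $(M_k,N_k]$ with phase greater than $\alpha$. Put $A(x)=\sum_k2^{a_k}g_k(x)$. The first $r+o(r)$ digits of $x$ determine $A(x)$ to within $2^{-r}$. So the graph of $A$ has upper box dimension one.

Fix $t\in T$ and the first $M_k$ digits of $x$, and write $h=h_k$. Up to a constant and an error of order $2^{-N_k}$,
\[
x+tA(x)=b+(t+2^{-a_k})\,2^{a_k}g_k(x),
\]
where $b$ has digits only in places of phase at most $\alpha$. To this accuracy, and up to rounding the exponents, the numbers $b$, $t+2^{-a_k}$ and $2^{a_k}g_k(x)$ have the form $\sum_{0\leq j<k^2}n_j2^{-(j+\gamma)h}$. Here the $n_j$ are integers with $|n_j|\lesssim2^{\gamma h}$, and $\gamma$ is $\alpha$, $s$ and $1-\alpha$ respectively.

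Since $s+(1-\alpha)=\alpha$, the right side has the same form with $\gamma=\alpha$ and $|n_j|\lesssim k^22^{\alpha h}$. As $M_k=o(N_k)$, the values of $x+tA(x)$ for fixed $t$ meet at most $2^{(\alpha+o(1))N_k}$ intervals of length $2^{-N_k}$. The set $T$ meets $2^{(s+o(1))N_k}$ such intervals.

Apply $A$ in each coordinate. The set
\[
\{(x+tA(x),t)\colon x\in[0,1)^n,\ t\in T\setminus\{0\}\}
\]
has Hausdorff dimension at most $s+n\alpha$, which is the right side of \eqref{bound}. The map $(y,t)\mapsto(y/t,1/t)$ preserves dimension and sends its lines to the lines $(A(x),x)$. These form a set of packing dimension $n$, and their directions contain an open set. Finitely many rotated copies of the image therefore form a sticky $s$-Furstenberg set. This completes the proof of Theorem \ref{main}.

\begin{thebibliography}{99}
\bibitem{BG} J.~Bourgain and A.~Gamburd. A spectral gap theorem in $SU(d)$. \emph{J. Eur. Math. Soc.} 14 (2012).
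\bibitem{CSWZ} A.~Cohen, P.~Shmerkin, H.~Wang and D.~Zakharov. Spread-out Furstenberg sets II: general configurations and fractal restricted projections. arXiv:2610.13682.
\bibitem{HS} M.~Hochman and P.~Shmerkin. Local entropy averages and projections of fractal measures. \emph{Ann. of Math.} 175 (2012).
\bibitem{KLT} N.~H.~Katz, I.~\L{}aba and T.~Tao. An improved bound on the Minkowski dimension of Besicovitch sets in $\RR^3$. \emph{Ann. of Math.} 152 (2000).
\bibitem{Ku} N.~Kulkarni. A Kakeya estimate for sticky sets using a planebrush. arXiv:2611.41538.
\bibitem{LL} J.~H.~Lutz and N.~Lutz. Algorithmic information, plane Kakeya sets, and conditional dimension. \emph{ACM Trans. Comput. Theory} 10 (2018).
\bibitem{MR} An.~Muchnik and A.~Romashchenko. Stability of properties of Kolmogorov complexity under relativization. \emph{Probl. Inf. Transm.} 46 (2010).
\bibitem{OA1} OpenAI. The Kakeya maximal conjecture in three dimensions. Preprint, 2026, github.com/openai/math.
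\bibitem{OA2} OpenAI. Every four-dimensional Kakeya set has full Hausdorff dimension. Preprint, 2026, github.com/openai/math.
\bibitem{OR} T.~Orponen and K.~Ren. On the projections of almost Ahlfors regular sets. Preprint, 2024.
\bibitem{OS1} T.~Orponen and P.~Shmerkin. Projections, Furstenberg sets, and the $ABC$ sum-product problem. arXiv:2301.10199.
\bibitem{OS2} T.~Orponen and P.~Shmerkin. Spread-out Furstenberg sets I: the sticky case. arXiv:2610.13677.
\bibitem{RC} M.~Rai Choudhuri. An improved bound on the Hausdorff dimension of sticky Kakeya sets in $\RR^4$. arXiv:2410.23579.
\bibitem{RW} K.~Ren and H.~Wang. Furstenberg sets estimate in the plane. arXiv:2308.08819.
\bibitem{TV} T.~Tao and V.~Vu. \emph{Additive Combinatorics}. Cambridge University Press, 2006.
\bibitem{WZ1} H.~Wang and J.~Zahl. Sticky Kakeya sets and the sticky Kakeya conjecture. arXiv:2210.09581.
\bibitem{WZ2} H.~Wang and J.~Zahl. Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions. arXiv:2502.17655.
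\bibitem{Wo} T.~Wolff. Recent work connected with the Kakeya problem. In \emph{Prospects in Mathematics}, Amer. Math. Soc., 1999.
\bibitem{Zh} R.~Zhang. On configurations where the Loomis--Whitney inequality is nearly sharp and applications to the Furstenberg set problem. \emph{Mathematika} 61 (2015).
\end{thebibliography}

\end{document}
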